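\documentclass[a4paper]{amsart}

\usepackage{amssymb,amsmath,enumerate}
\usepackage[T1]{fontenc}
\usepackage[top=3.5cm, bottom=3.5cm, left=3.2cm, right=3.2cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\Bbbk}
\newcommand{\coo}{\mathcal{O}}
\newcommand{\cai}{\mathcal{I}}
\newcommand{\cam}{\mathcal{M}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\hh}{\mathrm{h}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divi}{div}

\begin{document}

\title{The postulation problem for smooth space curves}
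\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that deciding which functions are Hilbert functions of smooth connected curves in $\PP^3$ is as hard as solving arbitrary polynomial equations. To every system of equations with integer coefficients we associate, in polynomial time, a numerical function that is realized by a smooth connected space curve over an infinite field if and only if the system has a solution in that field. Hence the set of Hilbert functions of smooth space curves depends on the characteristic, and membership in this set is NP-hard over the complex numbers. The curves we construct are linked to unions of primitive multiple lines. The main point is that the Hilbert function alone forces the existence of the lines and prescribes their incidences.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The classification of space curves by postulation}
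By a \emph{curve} we mean a locally Cohen-Macaulay closed subscheme $C\subset\PP^3$ of pure dimension one. Its \emph{postulation} is the function
\[
n\longmapsto \hh^0(\cai_C(n))=\dim \HH^0\big(\PP^3,\cai_C(n)\big).
\]
It carries the same information as the Hilbert function of $C$, and for large $n$ it gives the degree and the genus. The \emph{postulation problem} asks which functions occur when $C$ is smooth and connected. It grew out of Halphen's classification of space curves \cite{halphen}. For integral curves it is the first substantial case of the problem of describing the Hilbert functions of graded domains, considered by Stanley \cite{stanley}.

Several neighbouring problems have complete numerical solutions. Macaulay \cite{macaulay} characterized the Hilbert functions of all homogeneous ideals, and Geramita, Maroscia and Roberts \cite{GMR} those of radical ideals. For smooth arithmetically Cohen-Macaulay curves in $\PP^3$ the answer is due to Gruson and Peskine \cite{gp1}; see also \cite{MR}. Gruson and Peskine also determined the possible degrees and genera of smooth space curves \cite{gp2}. In each case the answer is a list of numerical conditions that can be checked quickly and in which the ground field does not appear.

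For curves that are not arithmetically Cohen-Macaulay, most work has been devoted to a part of the postulation problem. This is the \emph{maximum genus problem}, which retains only the degree, the genus and the least degree of a surface containing the curve; see \cite{gp1,BE,MS} for smooth curves. Beorchia, Lella and Schlesinger \cite{BLS} attacked its locally Cohen-Macaulay version by means of \emph{primitive multiple lines}, that is, curves supported on a line and locally contained in a smooth surface. Their conjecture on the postulation of these curves was proved in characteristic zero by Sammartano and Schlesinger \cite{SS}.

\subsection{Universality of the postulation problem}
In this paper we use primitive multiple lines to study the full postulation problem. We prove that it contains the problem of solving an arbitrary system of polynomial equations.

\begin{thm}\label{main}
To every finite system $\Sigma$ of polynomial equations with integer coefficients one can associate a function $h_\Sigma:\Z\to\Z$ such that, for every infinite field $\kk$, the following conditions are equivalent:
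\begin{enumerate}[(i)]
\item $\Sigma$ has a solution in $\kk$;
\item $h_\Sigma$ is the postulation of a smooth geometrically connected curve in $\PP^3_\kk$;
\item $h_\Sigma$ is the postulation of a geometrically integral curve in $\PP^3_\kk$;
\item $h_\Sigma$ is the postulation of a curve in $\PP^3_\kk$ whose surface of least degree is unique and geometrically integral.
\end{enumerate}
The function $h_\Sigma$ vanishes for $n<0$ and agrees with a polynomial for $n\geq n_0$. The table $h_\Sigma(0),\dots,h_\Sigma(n_0)$ and the polynomial can be computed in time polynomial in the size of $\Sigma$.
\end{thm}

Thus the postulation problem has no solution of the kind recalled above.

\begin{corollary}\label{consequences}
\leavevmode
\begin{enumerate}[(a)]
\item Let $\Pi$ be a finite set of primes. There is a function that is the postulation of a smooth connected space curve over an algebraically closed field $\kk$ if and only if $\operatorname{char}\kk\in\Pi$. There is another one for which the condition is $\operatorname{char}\kk\notin\Pi$.
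\item Over any fixed algebraically closed field, it is NP-hard to decide whether a function is the postulation of a smooth connected space curve.
\item There is a smooth connected complex space curve whose postulation is not that of any geometrically integral curve in $\PP^3_{\mathbb R}$.
\item An algorithm recognizing the postulations of smooth geometrically connected curves in $\PP^3_{\mathbb Q}$ would solve Hilbert's tenth problem over $\mathbb Q$.
\end{enumerate}
\end{corollary}

Statements (a) and (b) hold equally for Hilbert functions of homogeneous prime ideals in four variables. This number of variables is the least possible: over an algebraically closed field, a homogeneous prime in three variables is principal or generated by linear forms.

The closest earlier results are the universality theorems for planar configurations of Mn\"ev \cite{mnev} and Sturmfels \cite{sturmfels}, and Vakil's Murphy's law \cite{vakil}, which shows that Hilbert schemes of smooth curves in projective spaces have arbitrary singularities. Murphy's law is a local statement about the deformations of a chosen curve. For Theorem \ref{main} we have to control \emph{every} integral curve with a given postulation, in every component of the Hilbert scheme.

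The idea is as follows. We encode $\Sigma$ in the incidences of lines $L_1,\dots,L_r$, place the lines on a smooth surface of degree $s$, and link the divisor $Y=\sum m_iL_i$ to a smooth curve. The multiplicities $m_i$ are distinct and much larger than $s$. Conversely, any integral curve with the same postulation is linked to a curve $Y'$ with $\hh^1(\coo_{Y'}(n))=\hh^1(\coo_Y(n))$ for all $n$, lying on an integral surface of degree $s$ that may be very singular. On the normalization of this surface, the behaviour of the function $\hh^1$ for very negative $n$ is governed by a Zariski decomposition. The changes in its growth show that $Y'$ has at least $r$ branches of large multiplicity. The values near $n=0$ leave room for $r$ such branches only if they lie over $r$ distinct lines. Finally, the exact rates of growth count walks in the incidence graph of these lines, and this suffices to recover the incidences that encode $\Sigma$.

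\subsection{Content of the paper}
In Section \ref{lines} we translate $\Sigma$ into an incidence problem for lines in $\PP^3$. In Section \ref{function} we define $h_\Sigma$, and in Section \ref{construction} we construct the smooth curves. Section \ref{integral} is independent of the previous ones and studies curves on an arbitrary integral surface. We apply it in Section \ref{reduction} to recover the lines. Theorem \ref{main} and its corollary are proved in Section \ref{conclusion}.

We write $x_+=\max(x,0)$. For a vector $j$ we denote by $|j|$ the sum of its coordinates, and inequalities between vectors are meant coordinatewise. The indicator vector of a set $U$ is $\one_U$, and $\one$ is the vector with all coordinates equal to $1$. The degree of a coherent sheaf of dimension at most one is the coefficient of $n$ in its Hilbert polynomial.

\section{Configurations of lines in $\PP^3$}\label{lines}
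In this section $\kk$ is an infinite field. All constructions are independent of $\kk$ and take polynomial time. The first two lemmas are a variant of von Staudt's construction as used in \cite{mnev,sturmfels}. We give the details because Lemma \ref{corecohom} depends on the shape of the configuration.

\begin{lemma}\label{normalform}
One can associate to $\Sigma$ a finite set of unknowns $x_a$ and of relations of the form
\[
x_a+x_d=x_b+x_c\qquad\text{or}\qquad x_ax_d=x_bx_c\qquad (a\neq b,\ a\neq c),
\]
such that $\Sigma$ has a solution in $\kk$ if and only if the relations have a solution in pairwise distinct nonzero elements of $\kk$.
\end{lemma}

\begin{proof}
By introducing variables for intermediate results, we may assume that each equation of $\Sigma$ is a sum, with signs, of monomials of degree at most $2$ in variables $z_i$. Substitute $z_i=z_i'+z_i''+z_i'''$, multiply each equation by $\xi-1$ where $\xi$ is a new variable, and expand without collecting terms. Each equation becomes
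\begin{equation}\label{balanced}
\mu_1+\dots+\mu_n=\mu'_1+\dots+\mu'_n,
\end{equation}
with the same number of monomials on both sides. Take an unknown $x_\mu$ for each monomial $\mu$ of degree at most $3$ in $z_i',z_i'',z_i''',\xi$, and impose $x_{\mu\mu'}x_1=x_\mu x_{\mu'}$ whenever $\mu,\mu'\neq1$ and $\deg\mu\mu'\leq3$. For each equation \eqref{balanced} take new unknowns $\epsilon_1,\dots,\epsilon_n$ and $\tau_0,\dots,\tau_{2n-1}$, put $\tau_{2n}=\tau_0$, and impose
\[
\tau_p+\epsilon_p=\tau_{p-1}+x_{\mu_p},\qquad \tau_{n+p}+x_{\mu'_p}=\tau_{n+p-1}+\epsilon_p\qquad(1\leq p\leq n).
\]
The sum of these $2n$ relations is $\sum x_{\mu_p}=\sum x_{\mu'_p}$. So, given a solution in distinct nonzero elements, the ratios $x_\mu/x_1$ are the values of the monomials at a solution of the equations \eqref{balanced} with $\xi\neq1$. This yields a solution of $\Sigma$.

Conversely, let $(z_i)$ be a solution of $\Sigma$. Regard $z_i',z_i'',\xi$, and the unknowns $\epsilon_p,\tau_0$ of each equation, as indeterminates. Put $z_i'''=z_i-z_i'-z_i''$ and $x_\mu=\mu$, and define the other $\tau_p$ by the relations. All relations hold. The $x_\mu$ are distinct by unique factorization. The $\tau_p$ of one equation all involve $\tau_0$, and they involve different subsets of the $\epsilon_p$. So all unknowns are distinct nonzero polynomials, and we can specialize the indeterminates in the infinite field $\kk$.
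\end{proof}

We now define an abstract configuration $\mathcal K$ of points and lines. It has four \emph{long lines} $\ell_1,\dots,\ell_4$, a point $P_0$ on $\ell_1,\ell_2,\ell_3$, and for $q=1,2,3$ a point $P_q$ on $\ell_q$ and $\ell_4$. For each unknown there is a point $x_a$ on $\ell_1$. For each relation there are two new points $y,y'$ on $\ell_2$, and two new points $w,w'$, which lie on $\ell_3$ if the relation is additive and on $\ell_4$ if it is multiplicative. Each relation also contributes four \emph{short lines}
\[
\{x_a,y,w\},\qquad\{x_b,y',w\},\qquad\{x_c,y,w'\},\qquad\{x_d,y',w'\}.
\]
A \emph{realization} of $\mathcal K$ consists of distinct points and of lines in $\PP^2_\kk$ having exactly these incidences.

\begin{lemma}\label{planar}
The configuration $\mathcal K$ has a realization over $\kk$ if and only if $\Sigma$ has a solution in $\kk$.
\end{lemma}

\begin{proof}
Choose coordinates so that $P_0=[0:0:1]$, $P_1=[1:0:0]$, $P_2=[0:1:0]$ and $P_3=[1:-1:0]$. Write the other points of $\ell_1,\ell_2,\ell_3,\ell_4$ as $[1:0:x]$, $[0:1:y]$, $[1:-1:w]$ and $[1:-w:0]$. The line through $x$ and $y$ meets $\ell_3$ at $w=x-y$ and $\ell_4$ at $w=x/y$. So the four short lines of a relation imply that relation, and a realization gives a solution in distinct nonzero elements.

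Conversely, given such a solution, take an indeterminate $y$ for each relation and define $y',w,w'$ by the incidences. They are nonconstant functions of $y$. We have $y\neq y'$ because $x_a\neq x_b$, and $w\neq w'$ because $x_a\ne x_c$. Hence all points are distinct. A short line meets three of the long lines at its prescribed points. It meets the remaining long line at a point depending on $y$, whereas no point of $\mathcal K$ on that line depends on $y$. So there are no other incidences, and we conclude by specializing.
\end{proof}

A \emph{realization} of a graph over $\kk$ is a family of distinct lines $L_i\subset\PP^3_\kk$, indexed by the vertices, such that two lines meet if and only if the vertices are adjacent; see \cite{HMPS} for a general study of such realizations. If the graph is bipartite, no three lines are concurrent, and their union is a nodal curve.

Let $G_0$ be the following bipartite graph with vertex classes $A_0$ and $B_0$. The set $A_0$ consists of the points of $\mathcal K$ and of a vertex $\infty$. The set $B_0$ consists of the lines of $\mathcal K$ and of two vertices $b',b''$. A point is adjacent to the lines containing it, $\infty$ is adjacent to all of $B_0$, and $b',b''$ are adjacent to all of $A_0$. Let $\alpha=|A_0|$ and $\beta=|B_0|$, and let $e_0$ be the number of edges.

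\begin{prop}\label{core}
The graph $G_0$ has a realization over $\kk$ if and only if $\Sigma$ has a solution in $\kk$.
\end{prop}

\begin{proof}
Write $\kk^4=V'\oplus V''$, where $V'$ and $V''$ correspond to the skew lines $b'$ and $b''$. The lines meeting both are the points of $\PP(V')\times\PP(V'')=\PP^1\times\PP^1$, and two of them are skew if and only if they differ in both coordinates. We may assume that the line $\infty$ is $(\infty,\infty)$, so that the other lines of $A_0$ are points of $\mathbb A^2$. A line skew to $b'$ and $b''$ is the graph of an isomorphism $\varphi:V'\to V''$, and it meets the line $(p,q)$ if and only if $\varphi(p)=q$. If it meets $\infty$, this condition defines an affine line in $\mathbb A^2$. Hence a realization of $G_0$ gives one of $\mathcal K$.

Conversely, after a general projective transformation, the points of a realization of $\mathcal K$ lie in $\mathbb A^2$ and any two differ in both coordinates. Each line of $\mathcal K$ then comes from an isomorphism $\varphi$, unique up to a scalar. For general scalars all differences of these isomorphisms are invertible, so their graphs are pairwise skew. This realizes $G_0$, and we conclude by Lemma \ref{planar}.
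\end{proof}

\begin{lemma}\label{corecohom}
Let $X_0$ be the union of the lines of a realization of $G_0$. Then $\hh^1(\coo_{X_0}(n))=0$ for $n\geq3$, and
\[
\hh^1(\coo_{X_0}(n))=\tbinom{n+3}{3}-(n+1)(\alpha+\beta)+e_0\qquad\text{for }n=0,1,2.
\]
\end{lemma}

\begin{proof}
List the vertices in the order
\[
b',\ b'';\quad \infty,\ P_0,\ P_1,\ P_2;\quad \ell_1,\ \ell_2,\ \ell_4,\ P_3,\ \ell_3,\ \text{the other points};\quad\text{the short lines}.
\]
In these four groups, a vertex has $q=0,2,3,4$ earlier neighbours respectively. So $\coo_{X_0}(n)$ has a filtration with quotients $\coo_{\PP^1}(n-q)$. This gives the vanishing for $n\geq3$, and the bounds $\hh^0(\coo_{X_0}(1))\leq4$ and $\hh^0(\coo_{X_0}(2))\leq10$.

A quadric containing $X_0$ would contain three skew lines and so be smooth, with $A_0$ and $B_0$ in opposite rulings. This is impossible because $P_0$ and $\ell_4$ are not adjacent. As $X_0$ is connected, it follows that $\hh^0(\coo_{X_0}(n))=\binom{n+3}3$ for $n=0,1,2$. Finally $\chi\coo_{X_0}(n)=(n+1)(\alpha+\beta)-e_0$.
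\end{proof}

\section{The function $h_\Sigma$}\label{function}
We first enlarge $G_0$ so that its edges can be read from valences.

\begin{lemma}\label{labels}
There are positive integers $\lambda_a$, for $a\in A_0$, bounded by a polynomial in $\alpha$, with the following property: for each $b\in B_0$, the set of neighbours of $b$ is the only subset of $A_0$ on which the sum of the $\lambda_a$ takes the value it takes on that set.
\end{lemma}

\begin{proof}
Choose a bijection $\iota:A_0\to\{1,\dots,\alpha\}$, put $\Lambda=\alpha^5+1$ and let
\[
\lambda_a=\sum_{p=0}^4\iota(a)^p\Lambda^p+\sum_{q\,:\ \ell_q\text{ adjacent to }a}\Lambda^{4+q}.
\]
Consider the sum of the $\lambda_a$ over a subset. Its digits in base $\Lambda$ are the cardinality of the subset, the first four power sums of $\iota$ on it, and the numbers of its elements adjacent to each long line. These data characterize $A_0$, the set of neighbours of each long line, and every set of four elements.
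\end{proof}

Put $K=\alpha\beta+1$ and $v=2K\max\lambda_a$. Attach new vertices, by one edge each, to every $a\in A_0$ until its valence is $K\lambda_a$. Let $B$ consist of $B_0$ and of these new vertices. Then attach new leaves to every vertex of $B$ until its valence is $v$, and let $A$ consist of $A_0$ and of these leaves.

We obtain a bipartite graph $G$, with $r$ vertices and $e=v|B|$ edges. It is $G_0$ with trees attached, and every vertex of $G_0$ has at least as many new neighbours as old ones. We number the vertices from $1$ to $r$ so that $B_0=\{1,\dots,\beta\}$ and $B=\{1,\dots,|B|\}$. The valences $d_i$ satisfy $d_i=v$ for $i\in B$ and $d_i\leq v/2$ for $i\in A$.

For $\varepsilon\geq0$ we write $O(\varepsilon)$ for a real number of absolute value at most $r^{c_0}\varepsilon$, where $c_0$ is an absolute constant. We set
\[
s=(2r)^c,\qquad \sigma=s-2,\qquad M=s^7,\qquad m=(M,2M,\dots,rM),\qquad s'=|m|+1,
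\]
where the integer $c$ is an absolute constant, large compared with the finitely many exponents $c_0$ that occur below. In particular an integer that is $O(\sigma^{-1})$ is zero.

Let $W$ be the adjacency matrix of $G$ and let $Q=\sigma I-W$. For $j\in\Z^r$ put
\[
g_n(j)=n|j|-\tfrac12\big(j^{T}Qj-(s-4)|j|\big).
\]
If a realization of $G$ lies on a smooth surface of degree $s$, then $-Q$ is its intersection matrix, and $g_n(j)=-\chi\coo_{Y_j}(-n)$ for the effective divisor $Y_j=\sum j_iL_i$.

\begin{defn}\label{defh}
Let
\[
f(n)=\max_{\one\leq j\leq m}g_n(j)\qquad\text{for }n\geq1,
\]
and for $n\geq0$ let $f(-n)$ be the value given for $\hh^1(\coo_{X_0}(n))$ in Lemma \ref{corecohom}. Writing $p(n)=\hh^0(\coo_{\PP^3}(n))$, we define
\[
h_\Sigma(n)=p(n-s)+p(n-s')-p(n-s-s')+f(n+4-s-s').
\]
\end{defn}

This definition does not presuppose that $G$ has a realization. We denote by $Q_k$ and $W_k$ the submatrices with rows and columns $k,\dots,r$, and put
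\[
R_k=\one^TQ_k^{-1}\one,\qquad R_{r+1}=0,\qquad t_k=(k-\tfrac12)\sigma M.
\]
Note that $R_k=(r+1-k)\sigma^{-1}+O(\sigma^{-2})$.

\begin{lemma}\label{numerics}
The function $f$ has the following properties.
\begin{enumerate}[(i)]
\item $f(1)=e$ and $f(2)=e+r$.
\item If $u$ is an integer, $0\leq u\leq v$, and $n=\sigma+1-u$, then
\[
f(n)=(n-1)r+e+|B|(v-u)+\sum_{i\in A}(2d_i-u)_+.
\]
\item For $1\leq k\leq r+1$ there is a constant $c_k$ such that
\[
f(n+2)-f(n+1)=c_k+R_kn+O(1)\qquad\text{for }|n-t_k|\leq2M.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n\geq1$ and let $j$ attain the maximum defining $f(n)$. Increasing $j_i$ by one changes $g_n$ by $n-1-(Qj)_i$. Therefore
\begin{equation}\label{optimal}
(Qj)_i\leq n-1+\sigma\ \text{ for all }i,\qquad (Qj)_i\geq n-1\ \text{ if }j_i<m_i,
\end{equation}
the first inequality being obvious when $j_i=1$. At a largest coordinate we get $(\sigma-v)\max j_i\leq n-1+\sigma$. For $n\leq2$ this forces $j=\one$, and (i) follows from $g_n(\one)=(n-1)r+e$.

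In case (ii) it forces $j=\one+\one_U$ for a set $U$. If $U$ contains $e(U)$ edges, then
\[
g_n(\one+\one_U)-g_n(\one)=\sum_{i\in U}(d_i-u)+e(U).
\]
Adding vertices of $B$ to $U$ does not decrease this number. Once $U\supseteq B$, each $i\in A\cap U$ contributes $2d_i-u$. This proves (ii).

For (iii), let $|n-t_k|\leq3M$, and note that $0\leq\sigma j_i-(Qj)_i\leq vrM$. For $i<k$ we have $(Qj)_i\leq(k-1)\sigma M<n-1$, so $j_i=m_i$. For $i\geq k$ we have $\sigma j_i\leq n+\sigma+vrM<k\sigma M$, so $j_i<m_i$. By \eqref{optimal}, the vector $Q_k(j_i)_{i\geq k}$ is the sum of $n\one$, of a vector independent of $n$, and of a vector with entries in $[0,\sigma]$. The entries of $Q_k^{-1}$ are $O(\sigma^{-1})$, so $|j|=c_k+R_kn+O(1)$. We conclude because $f(n)-f(n-1)\leq|j|\leq f(n+1)-f(n)$.
\end{proof}

\section{Construction of smooth curves}\label{construction}
For a line bundle $\cam$ on a nodal union of lines and a set $V$ of these lines, let $\cam_V\subseteq\cam$ be the subsheaf of sections vanishing on the lines not in $V$. The next lemma is a form of a well known argument of Beauville \cite{beauville}.

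\begin{lemma}\label{generalbundle}
Over an algebraically closed field, a general line bundle of given multidegree on a nodal union of lines satisfies
\begin{equation}\label{generic}
\hh^0(\cam)=\max_V\chi(\cam_V).
\end{equation}
\end{lemma}

\begin{proof}
The inequality $\geq$ always holds. Let $n_i=\hh^0(\cam|_{L_i})$. The space $\HH^0(\cam)$ is defined in $\bigoplus\HH^0(\cam|_{L_i})$ by one equation for each node, which is a general linear combination of the two evaluations at that node. The rank of these equations is at least the rank obtained by keeping only one evaluation at each node. Hence it is at least the largest number of nodes that can be assigned to lines through them, with at most $n_i$ nodes assigned to $L_i$.

By K\"onig's theorem this number equals $\sum_{i\notin V}n_i+\nu(V)$ for some set $V$ of lines with $n_i>0$, where $\nu(V)$ counts the nodes lying on lines of $V$. So $\hh^0(\cam)\leq\sum_{i\in V}n_i-\nu(V)=\chi(\cam_V)$.
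\end{proof}

In the rest of this section we fix a realization of $G_0$ over the infinite field $\kk$, with union $X_0$. Given a realization of $G$, we write $X$ for the union of all its lines, and $X_U$ for the union of those indexed by $U$. We denote by $H$ the class of a plane section.

\begin{lemma}\label{goodsurface}
There are a realization of $G$ extending that of $G_0$ and a smooth surface $S\supset X$ of degree $s$, both defined over $\kk$, such that $\cam=\coo_S(-Y_j-nH)|_{X_U}$ satisfies \eqref{generic} for all $\one\leq j\leq m$, all $U$ and all $n\geq1$.
\end{lemma}

\begin{proof}
The extensions of the given realization form an irreducible $\kk$-rational variety $\mathcal X$: for each new line one chooses a general point on an earlier line and a general direction. The ideal of a union of $r$ linear subspaces is $r$-regular \cite{DS}. Hence the pairs $(X,F)$ with $F\in\HH^0(\cai_X(s))$ form a vector bundle $\mathcal T$ over $\mathcal X$, and $\cai_X(s-1)$ is globally generated.

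For $F$ to be singular at a given point is four conditions off $X$, two at a smooth point of $X$, and one at a node. So the open set $\mathcal T^\circ$ where $S=V(F)$ is smooth is nonempty (compare \cite{KA}). Condition \eqref{generic} is open, and it is automatic for large $n$. As $\kk$-points are dense in $\mathcal T$, it suffices to satisfy \eqref{generic} for one triple $(j,U,n)$ at a time, over the algebraic closure.

Remove from $X_U$ the lines not in $X_0$, one at a time and leaves first. When the line removed has negative degree, twist down the bundle at its point of attachment, if there is one. Each step changes $\hh^0$ by a number that depends only on the multidegree. By Lemma \ref{generalbundle} it is therefore enough that the line bundle left on the fixed curve $\bigcup_{i\in U\cap G_0}L_i$ be general. This bundle is the restriction of
\begin{equation}\label{class}
\coo_S\Big(-nH-\sum_{i\in G_0}j_iL_i\Big)\Big|_{X_0}\otimes\coo_{X_0}\Big(-\sum_l j'_lp_l\Big),
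\end{equation}
where the $p_l$ are the points at which new lines $L_l$ meet $X_0$, and $j'_l\in\{j_l,j_l+1\}$ is a fixed positive integer. We show that the classes \eqref{class} are dense in a component of $\Pic(X_0)$.

First, $\coo_S(L_i)|_{X_0}$, for $i\in G_0$, depends only on the differentials of $F$ at the nodes of $X_0$. Indeed, fix a general plane through $L_i$. It cuts on $S$ the line $L_i$ and a residual curve, which avoids the nodes of $X_0$. The residual curve meets the other lines of $X_0$ in points independent of $F$, and it meets $L_i$ in the zeros of a fixed partial derivative of $F$. If two equations have the same differentials at the nodes, the ratio of these derivatives is a rational function on $L_i$ equal to $1$ at the nodes. Extended by $1$ to the other lines, it gives a linear equivalence on $X_0$.

Next, at each node the differential varies in a one dimensional space, and for every $X$ these differentials can be prescribed independently. To see this, multiply the plane spanned by the two lines through a node by a general plane through each other line of $X$, and by a general form of degree $s-r+1$. The product is smooth at that node and singular at all the others. Consequently we can keep the first factor of \eqref{class} constant on a subset of $\mathcal T^\circ$ that dominates $\mathcal X$.

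Finally, let $T_i\subseteq\Pic^0(X_0)$ be the subtorus generated by differences of smooth points of $X_0$ lying on $L_i$. The $T_i$ generate $\Pic^0(X_0)$, and $\dim T_i$ is at most the number of nodes of $X_0$ on $L_i$, hence at most the number of points $p_l$ on $L_i$. As $T_i$ is divisible, it is also generated by the curve described by $j'_l(p_l-p)$, with $p\in L_i$ fixed. Adding such a curve to a proper irreducible subvariety of $T_i$ increases its dimension. So the second factor of \eqref{class} is dense in a component of $\Pic(X_0)$.
\end{proof}

Fix $X$ and $S$ as in the lemma, and let $Y=Y_m$. In the language of \cite{BLS}, this curve is a union of primitive multiple lines of type $s-2$.

\begin{prop}\label{cohomY}
We have $\hh^1(\coo_Y(-n))=f(n)$ for every $n\in\Z$.
\end{prop}

\begin{proof}
Let $n\leq0$. If $j\geq\one$ has largest coordinate $j_i\geq2$, the kernel of $\coo_{Y_j}(-n)\to\coo_{Y_j-L_i}(-n)$ is a line bundle on $L_i$ of degree at least $\sigma(j_i-1)-vj_i\geq0$. So $\hh^1(\coo_Y(-n))=\hh^1(\coo_X(-n))$. Removing a line that meets the others in a single point does not change this number. It therefore equals $\hh^1(\coo_{X_0}(-n))=f(n)$.

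Let $n\geq1$. For $\one\leq j\leq m$ we have $\hh^1(\coo_Y(-n))\geq\hh^1(\coo_{Y_j}(-n))\geq g_n(j)$. It remains to prove that $\hh^1(\coo_{Y_j}(-n))\leq f(n)$, which we do by induction on $|j|$. Let $U=\{i:j_i\geq2\}$ and
\[
\cam=\coo_S(-Y_{j-\one_U}-nH)|_{X_U}.
\]
For every $V\subseteq U$ there is an exact sequence
\[
0\to\cam_V\to\coo_{Y_j}(-n)\to\coo_{Y_{j-\one_V}}(-n)\to0.
\]
If $\hh^0(\cam)>0$, then by \eqref{generic} there is a nonempty $V$ with $\chi(\cam_V)=\hh^0(\cam)\geq\hh^0(\cam_V)$. Hence $\hh^1(\cam_V)=0$, and the induction hypothesis applies.

If $\hh^0(\cam)=0$, then each $\cam_{\{i\}}$ has negative degree, that is, $(Qj)_i-n<\sigma$ for $i\in U$. Define $j^{(q)}$ by $j_i^{(q)}=\max(j_i-q,1)$. The ideal of $Y_{j^{(q)}}$ in $Y_{j^{(q-1)}}$, twisted by $-n$, is $\cam$ for $q=1$. For $q\geq2$ it is a line bundle on the union of the lines with $j_i>q$, of degree
\[
(Qj^{(q)})_i-n\leq(Qj)_i-n-q(\sigma-v)<\sigma-2(\sigma-v)<0
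\]
on $L_i$. Since also $\HH^0(\coo_X(-n))=0$, we get $\HH^0(\coo_{Y_j}(-n))=0$. Thus $\hh^1(\coo_{Y_j}(-n))=g_n(j)\leq f(n)$.
\end{proof}

We recall the basic fact on liaison \cite{PS,MDP}. If a curve $C$ is properly contained in a complete intersection $Z$ of type $(s,s')$, then $\cai_Z:\cai_C$ defines a curve $Y$, and $\cai_C/\cai_Z\cong\omega_Y(4-s-s')$. As $\HH^1(\cai_Z(n))=0$, duality gives
\begin{equation}\label{liaison}
\hh^0(\cai_C(n))=p(n-s)+p(n-s')-p(n-s-s')+\hh^1\big(\coo_Y(s+s'-4-n)\big).
\end{equation}

\begin{corollary}\label{existence}
If $G_0$ has a realization over the infinite field $\kk$, then $h_\Sigma$ is the postulation of a smooth geometrically connected curve in $\PP^3_\kk$.
\end{corollary}

\begin{proof}
Each pencil $|H-L_i|$ on $S$ is base point free. So $s'H-Y=H+\sum m_i(H-L_i)$ is very ample, and a general member $C$ of this system is smooth and geometrically connected. It is linked to $Y$ by $S$ and a surface of degree $s'$. Now use \eqref{liaison} and Proposition \ref{cohomY}.
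\end{proof}

\section{Curves on an integral surface}\label{integral}
In this section the ground field is algebraically closed, $S=V(F)\subset\PP^3$ is any integral surface of degree $s\geq2$, and $Y\subset S$ is any curve.

Let $\pi:Y\to\PP^1$ be the projection from a line disjoint from $Y$, and write $\pi_*\coo_Y=\bigoplus_q\coo_{\PP^1}(a_q)$. The integers $a_q$ are equivalent to the spectrum of $Y$ in the sense of \cite{schlesinger}. We have $\hh^1(\coo_Y(-n))=\sum(n-1-a_q)_+$, and we put
\[
N(n)=\#\{q:a_q\leq n\}=\hh^1(\coo_Y(-n-2))-\hh^1(\coo_Y(-n-1)).
\]
If $Y_1\subseteq Y$ is a subcurve, then
\begin{equation}\label{subcurve}
\HH^0(\coo_{Y_1}(-n-1))=0\quad\Longrightarrow\quad\deg Y_1\leq N(n),
\end{equation}
because the summands with $a_q>n$ map to zero in $\pi_*\coo_{Y_1}$.

Let $\nu:S^\nu\to S$ be the normalization, and let $H$ be the pullback of a plane. As $F$ is irreducible, we can choose coordinates so that it is monic in a variable $x$ and $F_x=\partial F/\partial x\neq0$. The classical formula for the different gives
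\begin{equation}\label{conductor}
F_x\cdot\nu_*\coo_{S^\nu}\subseteq\coo_S(s-1).
\end{equation}
In particular $\nu_*\coo_{S^\nu}/\coo_S$ has degree at most $s(s-1)$. For an effective Weil divisor $Z$ on $S^\nu$, let $\overline Z\subset S$ be its scheme theoretic image. Then $\coo_{\overline Z}\subseteq\nu_*\coo_Z$ and $\deg\overline Z\geq H\cdot Z-s^2$.

We use Mumford's intersection pairing on Weil divisors of $S^\nu$ with real coefficients \cite{mumford,sakai}. It is defined by pulling back to a resolution $\rho$, the pullback being orthogonal to the exceptional curves. Effective divisors have effective pullback, distinct prime divisors have nonnegative intersection, disjoint ones have intersection zero, and the Hodge index theorem holds. We write $Z_E$ for the coefficient of the prime divisor $E$ in $Z$.

\begin{lemma}\label{layer}
Let $Z$ be an effective Weil divisor and $E$ a prime divisor on $S^\nu$, and let $\mathcal N=\coo(-Z)/\coo(-Z-E)$. Then $\chi(\mathcal N)\leq1-Z\cdot E$. If $(nH+Z)\cdot E>0$, then $\HH^0(\mathcal N(-n))=0$.
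\end{lemma}

\begin{proof}
Let $\widetilde E$ be the strict transform of $E$. The sheaf $\mathcal N$ embeds, with cokernel of finite length, in $\rho_*\coo_{\widetilde E}(-\lceil\rho^*Z\rceil)$. This line bundle on the integral curve $\widetilde E$ has degree at most $-Z\cdot E$.
\end{proof}

The proof of the next lemma follows Ramanujam's connectedness argument \cite{ramanujam}.

\begin{lemma}\label{nefvanishing}
Let $n\geq0$ be an integer and $Z$ an effective real divisor such that $nH+Z$ is nef. Then $\HH^0(\coo_{\lceil Z\rceil}(-n-1))=0$.
\end{lemma}

\begin{proof}
Let $Z'$ be an integral divisor with $0\leq Z'\leq\lceil Z\rceil$ and $Z'\neq\lceil Z\rceil$. Choose a component $E$ of $Z$ for which $\theta=Z'_E/Z_E$ is least. Then $\theta<1$, so $Z'+E\leq\lceil Z\rceil$. The divisor $Z'-\theta Z$ is effective and does not contain $E$, so
\[
Z'\cdot E\geq\theta Z\cdot E\geq-nH\cdot E.
\]
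By Lemma \ref{layer} the kernel of $\coo_{Z'+E}(-n-1)\to\coo_{Z'}(-n-1)$ has no sections. We conclude by induction, starting from $Z'=0$.
\end{proof}

Let $D$ be the Weil divisor on $S^\nu$ defined by the ideal of $Y$: thus $D_E$ is the least value of $\ord_E$ on $\cai_Y$. If $0\leq Z\leq D$, then $\overline Z\subseteq Y$.

For real $t\geq0$, consider the real divisors $0\leq Z\leq D$ such that $tH+Z$ is nef. They form a nonempty compact set, which is closed under taking coefficientwise maxima because distinct prime divisors meet nonnegatively. Let $D(t)$ be its largest element. This is Bauer's construction \cite{bauer} of the positive part $tH+D(t)$ in the Zariski decomposition of $tH+D$. Put
\[
y(t)=H\cdot D(t),\qquad \mathcal U(t)=\{E: D(t)_E<D_E\}.
\]
It follows from the definition that the coefficients of $D(t)$ are nondecreasing concave functions of $t$. Hence so is $y$, and the set $\mathcal U(t)$ is nonincreasing. By maximality,
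\begin{equation}\label{orthogonal}
(tH+D(t))\cdot E=0\qquad\text{for }E\in\mathcal U(t).
\end{equation}
For $t>0$ the divisor $tH+D(t)$ has positive square, so by the Hodge index theorem the intersection matrix $-Q_{\mathcal U(t)}$ of $\mathcal U(t)$ is negative definite. By continuity $\mathcal U$ is constant on some interval $[t,t+\varepsilon)$. So \eqref{orthogonal} gives the right derivative of $y$ (compare \cite{BKS}):
\begin{equation}\label{derivative}
y'(t+)=\mathbf h^TQ_{\mathcal U(t)}^{-1}\mathbf h,\qquad\mathbf h=(H\cdot E)_{E\in\mathcal U(t)}.
\end{equation}

The function $y$ approximates $N$ with an error that depends only on $s$.

\begin{prop}\label{sandwich}
For every integer $n\geq0$,
\[
y(n)-s^2\leq N(n)\leq y(n+s)+s^2.
\]
\end{prop}

\begin{proof}
The first inequality follows from Lemma \ref{nefvanishing} and \eqref{subcurve}, applied to the image of $\lceil D(n)\rceil$.

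For the second, let $\mathcal L=\mathcal Hom(\cai_{Y,S},\coo_S)$, regarded as a sheaf of rational functions. Then $\mathcal L/\coo_S\cong\omega_Y(4-s)$, and $\mathcal L\subseteq\nu_*\coo(D)$. Put $n'=n+s-2$. Let $Z$ be the least effective divisor on $S^\nu$ such that $\divi\varphi+Z\geq0$ for all nonzero $\varphi\in\HH^0(\mathcal L(n'))$. Then $Z\leq D$. The divisors $\divi\varphi+Z$ have no common component, because $Z$ is minimal and all forms of degree $n'$ occur among the $\varphi$. So $n'H+Z$ is nef, and $Z\leq D(n')$.

Since $\pi_*\omega_Y(n+2)=\bigoplus\coo_{\PP^1}(n-a_q)$, the global sections of $\omega_Y(n+2)$ generate a subsheaf of degree at least $N(n)$. These sections lift to $\mathcal L(n')$ because $\HH^1(\coo_S(n'))=0$. So the subsheaf is contained in a twist of $\nu_*\coo(Z)/\coo_S$, whose degree is at most $H\cdot Z+s^2\leq y(n+s)+s^2$.
\end{proof}

We now compare large values of $t$ with the value $N(0)$.

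\begin{prop}\label{distinctlines}
Suppose $N(0)=r<s$, and suppose $\mathcal U(t)$ has at least $r$ elements for some $t\geq2s^7$. Then $Y_{\mathrm{red}}$ is a union of $r$ distinct lines, and $\mathcal U(t)$ consists of exactly one prime divisor $E$ over each line. Each such $E$ maps isomorphically onto its line and satisfies $D_E\geq2s^2$, and $\ord_E$ takes the value $1$ on the local ring of $S$ along the line.
\end{prop}

\begin{proof}
We first prove that $D_E\geq2s^2$ for $E\in\mathcal U(t)$. By \eqref{subcurve} we have $\deg Y_{\mathrm{red}}\leq r$, so $Y_{\mathrm{red}}$ lies on a surface $S_1$ of degree $r$, for instance a cone. Let $\Delta\in|rH|$ be the divisor it cuts on $S^\nu$. Every component of $D$ is a component of $\Delta$, and
\[
\chi(\coo_\Delta)=\chi(\coo_{S\cap S_1})+r\deg(\nu_*\coo_{S^\nu}/\coo_S)\geq-\tfrac12rs(r+s-4).
\]
Let $E\neq E'$ be components of $\Delta$. Lemma \ref{layer} gives $\chi(\coo_{E+E'})\leq2-E\cdot E'$. The kernel $\mathcal J$ of $\coo_\Delta\to\coo_{E+E'}$ satisfies $\HH^0(\mathcal J(-1))=0$ by Lemma \ref{nefvanishing}, so $\chi(\mathcal J)\leq\deg\mathcal J\leq rs-2$. Therefore
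\[
E\cdot E'\leq rs+\tfrac12rs(r+s-4)\leq s^3.
\]
Since $\Delta\cdot E>0$ and the coefficients of $\Delta$ add up to at most $rs$, we deduce $E^2\geq-s^5$. For $E\in\mathcal U(t)$, equation \eqref{orthogonal} now gives $0\geq t-s^5D_E$, as claimed.

Let $\Gamma$ be a component of $Y_{\mathrm{red}}$, let $n_\Gamma$ be the number of elements of $\mathcal U(t)$ over it, and let $(R,\mathfrak m)$ be the completed local ring of $\PP^3$ at the generic point of $\Gamma$. Suppose $n_\Gamma>0$, and let $\widetilde R$ be the product of the completed local rings of $S^\nu$ along these $n_\Gamma$ divisors. The image of $R$ in $\widetilde R$ is $R/(\Phi)$, where $\Phi$ is a product of $n_\Gamma$ irreducible factors of $F$. By \eqref{conductor} this image contains $F_x\widetilde R$. Let $\mu=\mu_\Gamma$ be the $\mathfrak m$-adic order of $\Phi$, so that $n_\Gamma\leq\mu\leq s$.

For each of the divisors $E$ we have $\ord_EF_x\leq s(s-1)$, and $\ord_Ez\leq s$ for a general $z\in\mathfrak m$. As $D_E\geq2s^2$, the ideal of $Y$ maps into $z^\mu F_x\widetilde R$. It is therefore contained in $(\Phi,z^\mu)\subseteq\mathfrak m^\mu$. When $n_\Gamma=0$ we put $\mu_\Gamma=1$. In all cases $Y$ contains the curve $Y_1$ defined by the intersection of the symbolic powers $\cai_\Gamma^{(\mu_\Gamma)}$.

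The Hasse derivatives of order $q$ with respect to the homogeneous coordinates embed $\cai_\Gamma^{(q)}/\cai_\Gamma^{(q+1)}$ in a direct sum of copies of $\coo_\Gamma(-q)$. Hence $\HH^0(\coo_{Y_1}(-1))=0$, and \eqref{subcurve} gives
\[
r\leq\sum_\Gamma n_\Gamma\leq\sum_\Gamma\mu_\Gamma\leq\sum_\Gamma\binom{\mu_\Gamma+1}{2}\deg\Gamma=\deg Y_1\leq r.
\]
So every $\Gamma$ is a line with $n_\Gamma=\mu_\Gamma=1$. In particular $R/(\Phi)$ is regular, hence equal to $\widetilde R$, which gives the remaining assertions.
\end{proof}

\section{Reduction to a configuration of lines}\label{reduction}
We return to the notation of Section \ref{function}. This section is devoted to the proof of the following statement.

\begin{prop}\label{converse}
Let $\kk$ be a field, let $S\subset\PP^3_\kk$ be a geometrically integral surface of degree $s$, and let $Y\subset S$ be a curve with $\hh^1(\coo_Y(-n))=f(n)$ for all $n\geq1$. Then $G_0$ has a realization over $\kk$.
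\end{prop}

We work over the algebraic closure until the last step, and we use the notation of Section \ref{integral} for $Y$ and $S$.

\subsection{The lines}
By Lemma \ref{numerics}(iii) and Proposition \ref{sandwich},
\[
|y(n)-c_k-R_kn|\leq2s^2\qquad\text{for }n=t_k-M,\ t_k,\ t_k+M.
\]
Since $y$ is concave, $y'(t_k+)$ lies between the slopes of the two chords. Hence
\[
|y'(t_k+)-R_k|\leq4s^2/M=4s^{-5}\qquad(1\leq k\leq r+1).
\]
These $r+1$ derivatives are therefore distinct. By \eqref{derivative} the nested sets $\mathcal U(t_1),\dots,\mathcal U(t_{r+1})$ are distinct, so $\mathcal U(t_1)$ has at least $r$ elements. We have $t_1\geq2s^7$, and $N(0)=r$ by Lemma \ref{numerics}(i). By Proposition \ref{distinctlines} we can write
\[
\mathcal U(t_k)=\{E_k,\dots,E_r\},
\]
where the $L_i=\nu(E_i)$ are distinct lines with union $X=Y_{\mathrm{red}}$.

Define a symmetric matrix $W'=(w_{il})$ by $w_{il}=E_i\cdot E_l$ for $i\neq l$ and $w_{ii}=\sigma+E_i^2$. Let $b_i=\sum_lw_{il}$ be its row sums. As $H\cdot E_i=1$, formula \eqref{derivative} gives
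\begin{equation}\label{rates}
\one^T(\sigma I-W'_k)^{-1}\one=\one^T(\sigma I-W_k)^{-1}\one+O(\sigma^{-4})\qquad(1\leq k\leq r).
\end{equation}
For $i\neq l$ we have $0\leq w_{il}\leq1$, as one sees by intersecting $E_i$ with a plane that contains $L_l$ and not $L_i$. Moreover $w_{il}=0$ if the two lines are disjoint.

The summands of $\pi_*\coo_Y$ of positive degree map to zero in $\pi_*\coo_X$, and there are $r=\deg X$ other summands. So the former add up to $\pi_*\cai_{X,Y}$, and
\[
\chi(\coo_X)=\sum_{a_q\leq0}(1+a_q)=r-f(1)=r-e.
\]
Let $Z$ be an effective combination of the $E_i$. By the last assertion of Proposition \ref{distinctlines}, the ideal of $\overline Z$ in $\overline{Z+E_i}$ is nonzero. It is a subsheaf of $\coo(-Z)/\coo(-Z-E_i)$, which is a line bundle on $E_i\cong L_i$. By Lemma \ref{layer},
\begin{equation}\label{addline}
\deg\overline{Z+E_i}=\deg\overline Z+1,\qquad\chi(\coo_{\overline{Z+E_i}})\leq\chi(\coo_{\overline Z})+1-Z\cdot E_i.
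\end{equation}

\begin{lemma}\label{subsets}
For every set $U$ of vertices and every integer $0\leq u\leq v$,
\begin{equation}\label{star}
\sum_{i\in U}(b_i-u)+\sum_{i,l\in U,\ i<l}w_{il}\ \leq\ |B|(v-u)+\sum_{i\in A}(2d_i-u)_+.
\end{equation}
Furthermore $b_i\leq v$ for all $i$, and all entries of $W'$ are $O(1)$.
\end{lemma}

\begin{proof}
Let $Z=\sum_{i=1}^rE_i+\sum_{i\in U}E_i$ and $n=\sigma+1-u$. Then $Z\leq D$, so $-\chi\coo_{\overline Z}(-n)\leq f(n)$. Starting from $X$ and applying \eqref{addline}, we find
\[
-\chi\coo_{\overline Z}(-n)\geq n(r+|U|)-(r-e)-\sum_{i\in U}(1+\sigma-b_i)+\sum_{i,l\in U,\ i<l}w_{il}.
\]
So \eqref{star} follows from Lemma \ref{numerics}(ii). The case $u=v$, $U=\{i\}$ gives $b_i\leq v$.

Let $x=(\sigma I-W')^{-1}\one$. By \eqref{rates} we have $|x|=r\sigma^{-1}+O(\sigma^{-2})$. At a largest coordinate $x_i$, which is positive, we get $1\geq(\sigma-b_i)x_i\geq(\sigma-v)x_i$. Hence every coordinate of $x$ is $\sigma^{-1}+O(\sigma^{-2})$. The equation $(\sigma-w_{ii})x_i=1+\sum_{l\neq i}w_{il}x_l$ now shows that $w_{ii}=O(1)$.
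\end{proof}

We can therefore expand \eqref{rates} in powers of $\sigma^{-1}$. With $\omega_q(k)=\one^TW_k^q\one$ and $\omega'_q(k)=\one^T(W'_k)^q\one$, we obtain
\begin{equation}\label{walks}
\omega'_1(k)-\omega_1(k)+\sigma^{-1}\big(\omega'_2(k)-\omega_2(k)\big)=O(\sigma^{-2}).
\end{equation}
Here $\omega_1(k)$ is twice the number of edges of the subgraph $G_{\geq k}$ induced on $\{k,\dots,r\}$, and $\omega_2(k)$ is the sum of the squares of the valences in that subgraph.

\subsection{The incidence graph}
Let $G'$ be the incidence graph of the lines $L_1,\dots,L_r$, and let $d'_i$ be its valences. Put
\[
\kappa=\sum_{i\in A,\ l\in B}w_{il},\qquad\eta=(e-\kappa)+\sum_{l\in B}(v-b_l).
\]

\begin{lemma}\label{firstorder}
The graph $G'$ is bipartite with classes $A$ and $B$, and $d'_l=v$ for $l\in B$. We have $0\leq\eta=O(\sigma^{-1})$, and the entries of $W'$ differ from those of the adjacency matrix of $G'$ by $O(\eta+\sigma^{-2})$. Moreover $\omega'_1(1)=2e-\eta+O(\sigma^{-2})$.
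\end{lemma}

\begin{proof}
Let $X_A$ be the union of the lines indexed by $A$. Adding the other lines and applying \eqref{addline}, we get $r-e\leq\chi(\coo_{X_A})+|B|-\kappa$, that is,
\begin{equation}\label{cut}
0\leq|A|-\chi(\coo_{X_A})\leq e-\kappa.
\end{equation}
So all terms in the definition of $\eta$ are nonnegative. The cases $k=1$ and $k=|B|+1$ of \eqref{walks} give
\[
\sum_{i=1}^rb_i=2e+O(\sigma^{-1}),\qquad\sum_{i\in A}b_i-\kappa=O(\sigma^{-1}).
\]
As $e=v|B|$, subtraction gives $\eta=O(\sigma^{-1})$. The integer in the middle of \eqref{cut} is then zero, which means that the lines indexed by $A$ are pairwise disjoint. Inequality \eqref{cut} also holds with $B$ in place of $A$, so the same is true for $B$.

Thus $G'$ is bipartite and $X$ is nodal. Since $\chi(\coo_X)=r-e$, the graph $G'$ has $e$ edges. The sum of $1-w_{il}$ over these edges is $e-\kappa$, so $w_{il}=1+O(\eta)$ on each edge.

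For $k\in A$ the matrix $W'_k$ is diagonal and $W_k=0$. So \eqref{rates} gives $(\sigma-w_{kk})^{-1}=\sigma^{-1}+O(\sigma^{-4})$, that is, $w_{kk}=O(\sigma^{-2})$. For $k\in B$ we use $b_k=v+O(\eta)$ and the difference of \eqref{walks} for $k$ and $k+1$. They give
\[
w_{kk}+d'_k=v+O(\eta),\qquad w_{kk}+2d'_k=2v+O(\sigma^{-1}).
\]
Hence $d'_k=v$ and $w_{kk}=O(\eta)$. Finally $\omega'_1(1)=\sum_{i\in A}w_{ii}+\kappa+\sum_{l\in B}b_l=2e-\eta+O(\sigma^{-2})$.
\end{proof}

\begin{lemma}\label{secondorder}
The families $(d'_i)_{i\in A}$ and $(d_i)_{i\in A}$ agree up to a permutation. For every $k$, the graphs $G'_{\geq k}$ and $G_{\geq k}$ have the same sum of squares of valences.
\end{lemma}

\begin{proof}
Let $0\leq u\leq v/2$ be an integer. Apply \eqref{star} with $2u$ in place of $u$ and with $U=B\cup\{i\in A:d'_i>u\}$. By Lemma \ref{firstorder} the left hand side is $|B|(v-2u)+2\sum_{i\in A}(d'_i-u)_++O(\sigma^{-1})$. By integrality,
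\[
\sum_{i\in A}(d'_i-u)_+\leq\sum_{i\in A}(d_i-u)_+.
\]
Both sides vanish for $u=v/2$, so the inequality holds for all integers $u\geq0$. Now $\sum_{u\geq1}(d-u)_+=\binom d2$, and $\sum_{A}d'_i=\sum_Ad_i=e$. Hence the integer
\[
\theta=\sum_{i\in A}d_i^2-\sum_{i\in A}(d'_i)^2
\]
is nonnegative. If it is zero, all the inequalities are equalities, and the two families agree up to a permutation.

By Lemma \ref{firstorder} we have $\omega'_2(1)-\omega_2(1)=-\theta+O(\sigma^{-1})$. So \eqref{walks} for $k=1$ becomes
\[
\eta+\sigma^{-1}\theta=O(\sigma^{-2}).
\]
Both terms are nonnegative, hence $\theta=0$ and $\eta=O(\sigma^{-2})$.

Now $W'$ is the adjacency matrix of $G'$ up to $O(\sigma^{-2})$. The graphs $G'_{\geq k}$ and $G_{\geq k}$ have the same number of edges, namely $v$ for each of their vertices in $B$. So $\omega'_1(k)-\omega_1(k)=O(\sigma^{-2})$, and \eqref{walks} gives $\omega'_2(k)-\omega_2(k)=O(\sigma^{-1})$. The two sums of squares are therefore integers that differ by $O(\sigma^{-1})$, and they are equal.
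\end{proof}

\begin{proof}[Proof of Proposition \ref{converse}]
Renumber the lines indexed by $A$ so that $d'_i=d_i$. For $k\leq|B|+1$ this does not change the isomorphism class of $G'_{\geq k}$. Let $k\in B_0$, and in either of the two graphs let $d_{i,k}$ be the number of neighbours $\geq k$ of a vertex $i\in A$. Deleting the vertex $k$ from the subgraph on $\{k,\dots,r\}$ lowers the sum of the squares of the valences by
\[
v^2+v+2\sum_{i\text{ adjacent to }k}(d_{i,k}-1).
\]
By Lemma \ref{secondorder} the last sum has the same value in $G$ and in $G'$.

A vertex $i\in A\setminus A_0$ has valence $1$ and contributes $0$ to this sum. A neighbour $i\in A_0$ contributes a number between $K\lambda_i-\beta$ and $K\lambda_i$. Since $\alpha\beta<K$, dividing the sum by $K$ and rounding up gives the sum of the $\lambda_i$ over the neighbours of $k$ in $A_0$. By Lemma \ref{labels}, the vertex $k$ has the same neighbours in $A_0$ in the two graphs. So the lines indexed by $A_0\cup B_0$ realize $G_0$.

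It remains to see that they are defined over $\kk$. We have shown that $\pi_*\cai_{X,Y}$ is the positive part of $\pi_*\coo_Y$. So $\cai_{X,Y}$ is the image of $\HH^0(\coo_Y(-1))\otimes\coo_Y(1)\to\coo_Y$, and $X$ comes from a geometrically reduced curve over $\kk$. Its components are then defined over the separable closure of $\kk$. The Galois group preserves each set $\mathcal U(t_k)$, hence fixes each line. So every line is defined over $\kk$.
\end{proof}

\section{Universality of the postulation}\label{conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
Condition (i) implies (ii) by Proposition \ref{core} and Corollary \ref{existence}, and (ii) clearly implies (iii).

Since $f(n)=0$ for $n\leq-3$, we have $h_\Sigma(n)=p(n-s)+p(n-s')$ for $n\leq s'$. So a curve $C$ with postulation $h_\Sigma$ lies on no surface of degree less than $s$, on a unique surface $S$ of degree $s$, and on a surface $S'$ of degree $s'$ that does not contain $S$. If $C$ is geometrically integral, so is $S$, by minimality of $s$. Thus (iii) implies (iv).

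Assume (iv). Then $S\cap S'$ is a complete intersection. It contains $C$ properly because $f\neq0$, and so it links $C$ to a curve $Y\subset S$ defined over $\kk$. Comparing \eqref{liaison} with Definition \ref{defh}, we find $\hh^1(\coo_Y(-n))=f(n)$ for all $n$. Propositions \ref{converse} and \ref{core} give (i).

Finally, $r$, $s$ and $|m|$ are bounded by a polynomial in the size of $\Sigma$. For $n>\sigma rM+1$ we have $f(n)=g_n(m)$ by \eqref{optimal}, so we can take $n_0=\sigma rM+s+s'$. For smaller $n\geq1$, the function $-g_n$ is a sum of functions of one coordinate and of terms $-j_ij_l$. It is therefore submodular on the lattice $\{\one\leq j\leq m\}$, which is a lattice of subsets of a set with $|m|$ elements. A submodular function on such a lattice can be minimized in time polynomial in the size of the ground set \cite{schrijver}. So the table of $h_\Sigma$ can be computed in polynomial time.
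\end{proof}

\begin{proof}[Proof of Corollary \ref{consequences}]
For (a), let $n$ be the product of the primes in $\Pi$, and apply Theorem \ref{main} to the equation $n=0$ and to the equation $nz=1$. For (b), a Boolean formula in conjunctive normal form with three literals per clause is satisfiable if and only if a system consisting of the equations $z_i(z_i-1)=0$ and of one cubic equation for each clause has a solution. For (c), use the equation $z^2+1=0$. Statement (d) is the case $\kk=\mathbb Q$ of the theorem.
\end{proof}

\begin{remark}
The degrees of our curves are polynomial in the size of $\Sigma$, but they are very large, and we have not tried to reduce them. The integrality of the surface of least degree is used throughout Section \ref{integral}. We do not know whether a similar theorem holds for the class of all locally Cohen-Macaulay curves.
\end{remark}

\end{document}
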